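\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\1}{{\bf 1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Courant algebroids on associated varieties\\[1mm]
and an obstruction to chiral quantization}
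\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study which Poisson varieties occur as associated varieties of vertex algebras. For any vertex superalgebra $V$ whose $C_2$-algebra is finitely generated, we show that the second Chern class of the symplectic locus of $X_V$ is even on every 4-sphere. It follows that the closure of the minimal nilpotent orbit of $\so_{2r+1}$, $r\geq 4$, is not the associated variety of any such $V$. Thus not every conical symplectic singularity has a chiral quantization, even a non-strict one. Conversely, we show that this parity is the only obstruction for minimal nilpotent orbits, and for the symplectic varieties induced from representations of semisimple subgroups.
\end{abstract}

\section{Introduction}

Every vertex algebra $V$ has a Poisson algebra $R_V=V/C_2(V)$, whose reduced spectrum $X_V$ is called the associated variety of $V$ (see \cite{z,a1}). Following Arakawa \cite{a3}, one calls $V$ a chiral quantization of a Poisson variety $X$ if $X_V\cong X$. The quantization is strict if, in addition, the associated graded algebra of $V$ is the ring of functions on the arc space of $X$. The Higgs branch of a four-dimensional $\mathcal{N}=2$ superconformal field theory is conjecturally an associated variety (see \cite{ber}). Chiral quantizations have been found for many nilpotent orbit closures \cite{a2,am,fs}, for the Moore--Tachikawa varieties \cite{a3}, for symmetric powers of the plane \cite{akm}, for hypertoric varieties \cite{afm}, and for other Hamiltonian reductions \cite{ads} (see also \cite{csyz}). These constructions raise the question whether every affine symplectic variety, or at least every conical symplectic singularity, has a chiral quantization. The known obstruction theories \cite{gms,bn} concern the strict case. They do not answer the question, because nilpotent elements of $R_V$ can cancel an obstruction, as the fermions do in the chiral de Rham complex \cite{msv}. To our knowledge, no symplectic variety has been excluded so far.

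Courant algebroids were introduced in \cite{lwx} as doubles of Lie bialgebroids. Yamskulna \cite{y} showed that the degree-zero and degree-one subspaces of an $\N$-graded vertex Poisson algebra form a Courant algebroid, and that every Courant algebroid arises in this way. The point is that the products $a_0b$ and $a_1b$ alone already carry a geometric structure. A related structure on any vertex Lie algebra appears in \cite{ez}. On the geometric side, \v{S}evera \cite{se} and Bressler \cite{br} showed that the first Pontryagin class of a transitive Courant algebroid vanishes.

In this paper we answer the question above in the negative. Let $V$ be a vertex superalgebra with $R_V$ finitely generated, and let $U$ be the open set of smooth points of $X_V$ at which the Poisson bracket is nondegenerate. We prove that
$$\int_{S^4}c_2(\varphi^*TU)\in 2\Z\quad\text{for every continuous map }\varphi:S^4\rightarrow U$$
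(Theorem \ref{main}). No grading, conformal vector or simplicity is assumed. The proof starts from the truncation idea of \cite{y}. In place of a grading we use reduction modulo $C_2(V)$ and nilpotents, and we obtain the identities of a Courant algebroid over the ring of functions on $X_V$. At a point of $U$ the pairing is the sum of two terms. One is $-\frac12$ times the trace form of the symplectic Lie algebra. The other is a form $\kappa$ on a Lie algebra made from the nilradical of $R_V$. The Courant identities force the characteristic numbers of the two terms to cancel, and we prove that $\kappa$ is integral. As applications, we show that a minimal nilpotent orbit closure is an associated variety if and only if the Lie algebra is not of type $B_r$ with $r\geq4$ (Theorem \ref{minimal}). We also decide which of the smooth varieties $G\times_K(\kk^\perp\oplus W)$, with $G$ and $K$ semisimple, are associated varieties (Theorem \ref{induced}). We do not know whether the parity condition is sufficient for all conical symplectic singularities.

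The closest earlier result is due to Arakawa and Moreau \cite{am}. They showed that the minimal $W$-algebra of $\so_{2r+1}$, $r\geq4$, is never $C_2$-cofinite; its two affine levels cannot both be integers. This rules out quotients of affine vertex algebras as chiral quantizations of the minimal orbit. That method needs affine currents in $V$, whereas our theorem needs no symmetry of $V$ or of $X_V$. Our integrality theorem extends the theorem of Dong and Mason \cite{dm} on $C_2$-cofinite vertex operator algebras. Its proof adapts their comparison of charge with weight, which rests on \cite{gn}. The parity itself is a form of Witten's $SU(2)$ anomaly \cite{w}. Similar conditions occur in \cite{bdfrt,bsv}, and anomaly matching on Higgs branches is studied in \cite{stz}.

The plan is the following. Section 2 collects what we need on associated varieties and characteristic numbers. In Section 3 we derive the Courant identities and compute the pairing. In Section 4 we prove that $\kappa$ is integral, and in Section 5 we prove the parity theorem. Section 6 treats nilpotent orbits. In Section 7 we construct chiral quantizations of the induced varieties that satisfy the parity condition.

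We work over $\C$, and $\N=\{0,1,2,\dots\}$. Superscripts $+$ and $-$ denote even and odd parts. The vertex algebra identities that we use are listed in the appendix.

\section{Associated varieties, and characteristic numbers}

In this section we fix notation and recall some known results.

Let $V$ be a vertex superalgebra with vacuum $\1$ and translation operator $\partial$. Let $C_2(V)$ be the span of the vectors $u_{-2}v$. Then $R=R_V=V/C_2(V)$ is a Poisson superalgebra with
$$\bar a\,\bar b=\overline{a_{-1}b},\qquad \{\bar a,\bar b\}=\overline{a_0b}.$$
{\em We always assume that $R$ is finitely generated.} Let $N$ be the ideal of nilpotent elements of $R$. It contains $R^-$, and $N^\nu=0$ for some $\nu\geq1$. The algebra $R^+$ is finitely generated, and its nilradical $N^+$ is stable under every derivation of $R^+$. Hence $A=R/N=R^+/N^+$ is a Poisson algebra.

\begin{de}\cite{a1}
The {\em associated variety} of $V$ is $X_V=\Spec A$. We say that a Poisson variety {\em is an associated variety} if it is isomorphic, as a Poisson variety, to $X_V$ for some $V$ as above. The {\em symplectic locus} $U\subset X_V$ is the set of smooth points at which the bracket is nondegenerate.
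\end{de}

We set
$$I=\{a\in V^+\mid \bar a\in N^+\}.$$
For $a\in I$ and $b\in V^+$, both $a_0b$ and $b_0a$ lie in $I$. For a point $x\in X_V$, let $\chi:V\rightarrow\C$ be evaluation at $x$. Let $J=\ker\chi$, and let $\m$ be the image of $J$ in $R$. Then $V=\C\1\oplus J$, the space $J$ contains $I$ and $V^-$, and for all $v\in V$ we have
\begin{eqnarray}
& &\chi(a_nv)=0\quad\text{for }a\in J,\ n<0,\label{chi1}\\
& &\chi(a_0v)=\chi(v_0a)=0\quad\text{for }a\in I.\label{chi2}
\end{eqnarray}

\begin{prop}\label{li}\cite{li}
Let $F^p$ be the span of the vectors $a^1_{-n_1-1}\cdots a^r_{-n_r-1}b$ with $n_i\in\N$ and $\sum n_i\geq p$. Then $F^0=V$, $F^1=C_2(V)$, and $a_nF^p\subset F^{p-n}$ for $n\in\N$. The space $\gr V=\coprod_p F^p/F^{p+1}$ is a supercommutative differential algebra, with product induced by $a_{-1}b$ and derivation induced by $\partial$. It is generated by $R=\gr^0V$ as a differential algebra.
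\end{prop}

The next lemma is a variant of a classical lemma of Levi \cite{le}.

\begin{lem}\label{levi}
Let $y_1,\dots,y_l\in N$ be even or odd, and let $0\leq j_i<s$ for all $i$. If $l>(\nu-1)s$, then $(\partial^{j_1}y_1)\cdots(\partial^{j_l}y_l)=0$ in $\gr V$.
\end{lem}

\begin{proof}
Let $p=\sum j_i$, and let $\Phi(z_1,\dots,z_l)$ be the homogeneous component of degree $p$ of $(e^{z_1\partial}y_1)\cdots(e^{z_l\partial}y_l)$. Since $e^{z\partial}$ is multiplicative and $N^\nu=0$, the polynomial $\Phi$ vanishes whenever $\nu$ of its variables are equal. Hence it vanishes on $\{0,\dots,s-1\}^l$. Let $\Delta_i$ be the forward difference in $z_i$. Then $(\Delta_1^{j_1}\cdots\Delta_l^{j_l}\Phi)(0)$ is a linear combination of values of $\Phi$ on that set. It also equals the product in the statement, because this difference operator kills every monomial of degree $p$ other than $z_1^{j_1}\cdots z_l^{j_l}$.
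\end{proof}

Let $H$ be a connected complex Lie group and $q$ an invariant symmetric bilinear form on its Lie algebra. Principal $H$-bundles on $S^4$ correspond to elements $\gamma\in\pi_3(H)$. If $F$ is the curvature of a connection on such a bundle, we set
$$q(\gamma)=\frac1{8\pi^2}\int_{S^4}q(F\wedge F).$$
The following facts are standard consequences of Chern--Weil theory, the Levi decomposition, and Bott's description of $\pi_3$.

\begin{prop}\label{cw}\ \
\begin{enumerate}
\item The number $q(\gamma)$ is independent of the connection and additive in $\gamma$. If $q=\tr_M$ is the trace form of a module $M$, it is the second Chern number of the associated vector bundle.
\item The group $\pi_3(H)$ is generated by the classes $\gamma_\iota$ of homomorphisms $\iota:SL_2\rightarrow H$. With a suitable orientation, $q(\gamma_\iota)=q(e,f)$, where $(e,h,f)$ is the $\mathfrak{sl}_2$-triple defined by $\iota$.
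\item If $H$ is semisimple, then $\pi_3(H)$ is free on the classes of long root homomorphisms, one for each simple factor. Invariant forms are thus identified with ${\rm Hom}(\pi_3(H),\C)$.
\end{enumerate}
\end{prop}

A transitive Lie algebroid over a manifold with $\pi_2=0$ is integrable (see \cite{ma}, and Theorem 4.1 of \cite{cf}). We use the following special case.

\begin{prop}\label{integ}
Every transitive Lie algebroid over $S^4$ is the Atiyah algebroid of a principal bundle whose structure group is connected and simply connected.
\end{prop}

\section{From vertex algebras to Courant algebroids}

We first extract the Courant identities from the products $a_0b$ and $a_1b$. We then compute the pairing at a point of $U$, and show that its characteristic form is exact.

For $a,b\in V^+$ we set $[a,b]=a_0b$. Let $\rho(a)$ be the derivation $\{\bar a,\cdot\}$ of $A$, and let $\la a,b\ra$ be the image of $a_1b$ in $A$.

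\begin{prop}\label{courant}
The space $V^+$ is a Leibniz algebra, $\rho$ is a homomorphism, and $\la\cdot,\cdot\ra$ is symmetric. For $a,b,c\in V^+$,
\begin{eqnarray}
\rho(c)\la a,b\ra&=&\la[c,a],b\ra+\la a,[c,b]\ra,\label{c1}\\
\rho(c)\la a,b\ra&=&\la[a,b]+[b,a],c\ra.\label{c2}
\end{eqnarray}
\end{prop}

\begin{proof}
By (\ref{comm}), $c_0$ is a derivation of every product of $V$. This gives the Leibniz identity, the statement on $\rho$, and (\ref{c1}). By (\ref{skew}), we have $a_1b-b_1a\in\partial V\subset C_2(V)$, and $a_0b+b_0a=\partial w$ for some $w\in a_1b+\partial V$. Since $(\partial w)_1c=-w_0c$ has image $\rho(c)\la a,b\ra$ in $A$, we obtain (\ref{c2}).
\end{proof}

\begin{rem}
Let $B$ be the quotient of $V^+$ by the elements $a$ with $\rho(a)=0$ and $\la a,V^+\ra=0$. The proof shows that $\partial$ induces a map $A\rightarrow B$, and that $A\oplus B$ is a 1-truncated conformal algebra in the sense of \cite{gms,y}. Thus we have the axioms of a Courant $A$-algebroid that do not involve an $A$-module structure on $B$. These are all that we need.
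\end{rem}

Fix $x\in X_V$. By (\ref{iter}) and (\ref{chi1}), for $c,d\in J^+$, $b\in V^+$ and homogeneous $u,v\in V$, we have
\begin{equation}\label{prod}
\chi((c_{-1}d)_1b)=\chi(d_0c_0b),\qquad \chi((u_{-2}v)_1b)=\pm\chi(v)\chi(u_0b).
\end{equation}

\begin{lem}\label{kappa}
The space $\n_x=N^+/\m^+N^+$ is a finite-dimensional Lie algebra under the Poisson bracket. The formula $\kappa_x(a,b)=\chi(a_1b)$, for $a,b\in I$, defines an invariant symmetric form on $\n_x$.
\end{lem}

\begin{proof}
The first statement follows from $\{N^+,R^+\}\subset N^+\subset\m^+$. The kernel of $I\rightarrow\n_x$ is spanned by the vectors $c_{-1}d$ with $c\in J^+$, $d\in I$, and the even vectors $u_{-2}v$. For $b\in I$, both expressions in (\ref{prod}) vanish by (\ref{chi2}). Hence $\kappa_x$ is well defined. It is invariant by (\ref{c1}), since $\rho(I)=0$.
\end{proof}

The module of K\"ahler differentials $\Omega_{R^+}$ is a Lie algebroid with $[d\bar a,d\bar b]=d\{\bar a,\bar b\}$ and anchor $d\bar a\mapsto\{\bar a,\cdot\}$. Since $N^+$ is a Poisson ideal, this structure descends to $\Omega_{R^+}\otimes_{R^+}A$. Let $\A$ be its restriction to $U$, and let $\n$ be the restriction of $N^+/(N^+)^2$ to $U$. As $U$ is smooth, the conormal sequence
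$$0\rightarrow\n\rightarrow\A\rightarrow\Omega_U\cong TU\rightarrow0$$
is exact and locally split. The last map is the anchor. A local splitting gives a connection on the coherent sheaf $\n$, so $\n$ and $\A$ are locally free. Thus $\A$ is a transitive Lie algebroid with isotropy Lie algebras $\n_x$. The forms $\kappa_x$ are the fibres of a bilinear form $\kappa$ on $\n$ induced by $\la\cdot,\cdot\ra$. By (\ref{c1}), $\kappa$ is $\A$-invariant.

Let $x\in U$, and let $a\in V^+$ be such that $\rho(a)$ vanishes at $x$. The value of $d\bar a$ at $x$ is then an element $a^{\n}\in\n_x$. Also, $\rho(a)$ induces a linear operator $a^{\sharp}$ on $T_x^*U$.

\begin{prop}\label{local}
Let $x\in U$, and let $a,b\in V^+$ be such that $\rho(a)$ and $\rho(b)$ vanish at $x$. Then
$$\la a,b\ra(x)=\kappa_x(a^{\n},b^{\n})-\tfrac12\tr(a^\sharp b^\sharp).$$
\end{prop}

\begin{proof}
Since the bracket is nondegenerate at $x$, the image of $a$ in $A$ has a critical point at $x$. Hence
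$$a=\chi(a)\1+a'+\sum_ic^i_{-1}d^i\quad\text{with }a'\in I,\ c^i,d^i\in J^+,$$
and similarly for $b$. The vacuum contributes to neither side. If $a,b\in I$, the formula is the definition of $\kappa_x$. By bilinearity and symmetry, it remains to treat $a=c_{-1}d$ with $c,d\in J^+$. In this case $a^\n=0$.

Let $\omega(c,d)=\{c,d\}(x)$ be the symplectic form on $T^*_xU$, where we use the same letter for a vector and its differential. Then $a^\sharp y=\omega(d,y)c+\omega(c,y)d$, and $b^\sharp$ is skew with respect to $\omega$. Therefore
$$\tr(a^\sharp b^\sharp)=\omega(d,b^\sharp c)+\omega(c,b^\sharp d)=2\omega(d,b^\sharp c).$$
By (\ref{prod}), we have $\la a,b\ra(x)=\{d,\{c,b\}\}(x)=-\omega(d,b^\sharp c)$.
\end{proof}

Now let $\varphi:\Sigma\rightarrow U$ be a smooth map from a smooth manifold. Choose finitely many $a^\alpha\in V^+$ whose images generate $A$. The vector fields $\rho(a^\alpha)$ span $TU$. Hence there are smooth complex 1-forms $\theta^\alpha$ on $\Sigma$ such that
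\begin{equation}\label{theta}
d(\varphi^*g)=\sum_\alpha\theta^\alpha\,\varphi^*(\rho(a^\alpha)g)
\end{equation}
for every local holomorphic function $g$ on $U$. We extend the operations to $V^+$-valued forms by
$$[\xi\otimes a,\eta\otimes b]=\xi\wedge\eta\otimes[a,b],\qquad
\la\xi\otimes a,\eta\otimes b\ra=\varphi^*\la a,b\ra\,\xi\wedge\eta,$$
and we set
$$\theta=\sum_\alpha\theta^\alpha\otimes a^\alpha,\qquad\Theta=[\theta,\theta],\qquad F=d\theta+\tfrac12\Theta.$$
Applying $d$ to (\ref{theta}), we see that for $v,w\in T_p\Sigma$ the vector field $\rho(F(v,w))$ vanishes at $\varphi(p)$.

The next theorem is the argument of \cite{se,br}, carried out with only the identities of Proposition \ref{courant}.

\begin{thm}\label{exact}
We have $\la F,F\ra=d\left(\la\theta,d\theta\ra+\frac13\la\theta,\Theta\ra\right)$.
\end{thm}

\begin{proof}
Let $D=d+[\theta,\cdot]$. By (\ref{c1}) and (\ref{theta}),
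\begin{equation}\label{D}
d\la\xi,\eta\ra=\la D\xi,\eta\ra+(-1)^{\deg\xi}\la\xi,D\eta\ra.
\end{equation}
For a 2-form $\eta=\sum\eta^\beta\otimes b^\beta$, set
$$P(\eta)=\la[\theta,\eta],\theta\ra,\qquad Q(\eta)=\la[\eta,\theta],\theta\ra.$$
Consider the form $\sum\theta^\gamma\wedge\eta^\beta\wedge\theta^\alpha\,\varphi^*(\rho(a^\gamma)\la b^\beta,a^\alpha\ra)$. By (\ref{c1}), it equals $P(\eta)+\la\eta,\Theta\ra$. By (\ref{c2}), it equals $-P(\eta)-Q(\eta)$. Hence
\begin{equation}\label{PQ}
2P(\eta)+Q(\eta)+\la\eta,\Theta\ra=0.
\end{equation}
The Leibniz identity gives $[\Theta,\theta]=2[\theta,\Theta]$. So (\ref{PQ}) yields $P(\Theta)=-\frac14\la\Theta,\Theta\ra$. Since $d\Theta=[d\theta,\theta]-[\theta,d\theta]$, it follows from (\ref{D}) and (\ref{PQ}) that
\begin{eqnarray*}
d\la\theta,d\theta\ra&=&\la d\theta,d\theta\ra+\la d\theta,\Theta\ra+P(d\theta),\\
d\la\theta,\Theta\ra&=&\la d\theta,\Theta\ra+\la\Theta,\Theta\ra+Q(d\theta)-P(d\theta)+P(\Theta)\\
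&=&-3P(d\theta)+\tfrac34\la\Theta,\Theta\ra.
\end{eqnarray*}
The first expression plus one third of the second is $\la F,F\ra$.
\end{proof}

\section{Affine Lie algebras associated with points of $X_V$}

Our aim here is to show that $\kappa_x$ is integral. The algebra $V$ need not contain any affine currents. We therefore construct a module for the affinization of $\n_x$ from the functional $\chi$.

Fix $x\in X_V$. For an even or odd $a\in J$, we call $a_n$ a {\em mode of degree} $n+\frac12$. If $a\in I$, we may also count $a_n$ as a mode of degree $n$. Operators on $V$ act on $V^*$ from the right, by composition. For $d\in\frac12\Z$, let $M_d\subset V^*$ be the span of the functionals
$$\chi\,a^1_{n_1}\cdots a^r_{n_r}\qquad(r\geq0)$$
in which the modes have total degree at most $d$. A mode of degree $i$ maps $M_d$ into $M_{d+i}$.

\begin{lem}\label{M}
The space $M_d$ is spanned by those of the above functionals in which all $n_i\geq0$. Consequently, $M_d=0$ for $d<0$, and $M_d$ vanishes on $F^p$ for $p>d$.
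\end{lem}

\begin{proof}
Let $a_m$ and $b_n$ be modes of total degree $i$. In (\ref{comm}), write $a_jb=\chi(a_jb)\1+c^j$ with $c^j\in J$. Each $c^j_{m+n-j}$ is a mode of degree at most $i$; for $a,b\in I$ and $j=0$ this uses $a_0b\in I$. A scalar term occurs only if $m+n=j-1$. By (\ref{chi2}), it also requires $j\geq1$ when $a$ or $b$ lies in $I$. So a scalar term occurs only if $i\geq0$.

Therefore, replacing two adjacent modes by their supercommutator shortens a product without raising its degree. A mode with negative index can be moved to the left, where it annihilates $\chi$ by (\ref{chi1}). The first statement follows by induction on $r$. The others follow from it, from Proposition \ref{li}, and from $\chi(F^1)=0$.
\end{proof}

We set $\gr M=\coprod_dM_d/M_{d-1/2}$. By Lemma \ref{M}, $\chi$ is a nonzero element of degree zero.

\begin{lem}\label{affine}
For $a\in I$, the operator of degree $n$ that $a_n$ induces on $\gr M$ depends only on the class of $a$ in $\n_x$. These operators make $\gr M$ a right module with relations
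$$[a_m,b_n]=[a,b]_{m+n}+m\,\delta_{m+n,0}\,\kappa_x(a,b),$$
and $\chi a_n=0$ for $n\leq0$.
\end{lem}

\begin{proof}
For the first statement, we must show that $w_n$ maps $M_d$ into $M_{d+n-1/2}$ in the following two cases.

Case I: $w=c_{-1}b$ with $c\in J^+$, $b\in I$. By (\ref{iter}), $w_n$ is a sum of products of $c_i$ and $b_{n-1-i}$. Each has degree $n-\frac12$.

Case II: $w=u_{-2}v$. We may assume that $u\in J$, since $\1_{-2}=0$. By (\ref{iter}), $w_n$ is a linear combination of products of $u_i$ and $v_{n-2-i}$. For $v\in J$, each has degree $n-1$. For $v=\1$, only $u_{n-1}$ remains, and it has degree $n-\frac12$.

In both cases, only finitely many terms act nontrivially on $M_d$. Indeed, the degrees of the left factors tend to $-\infty$, and Lemma \ref{M} applies.

Now let $a,b\in I$, and use the notation of the previous proof. For $j\geq1$, the mode $c^j_{m+n-j}$ has degree less than $m+n$. A scalar term contributes on $\gr M$ only if $m+n=0$ and $j=1$. This gives the relations. The last statement is (\ref{chi1})--(\ref{chi2}).
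\end{proof}

\begin{lem}\label{bound}
Let $h\in I$. There is a constant $C$ such that, for every integer $n\geq1$, the space $M_n$ is finite-dimensional and the eigenvalues of $h_0$ on $M_n$ have absolute value at most $C(\sqrt n+1)$.
\end{lem}

\begin{proof}
Let $T=2n+1$, and let $S$ be the span of the vectors $c^1_{-1}\cdots c^T_{-1}v$ with $c^i\in J$, $v\in V$. The operator $h_0$ preserves $J$, $S$, and every $F^p$. By Lemma \ref{M}, $M_n$ vanishes on $F^{n+1}+S$. The space $V/(F^{n+1}+S)$ has a filtration whose successive quotients are quotients of the spaces
$$Q_p=\gr^pV/\m^T\gr^pV,\qquad0\leq p\leq n.$$
So it is enough to prove the assertions for each $Q_p$.

The operator $h_0$ induces a derivation $\delta$ of $\gr V$ that commutes with $\partial$, and $\delta R\subset N$. Let $\lambda_1,\dots,\lambda_k$ be its eigenvalues on $\m/\m^2$, with multiplicity. They do not depend on $n$. Choose even or odd elements $y_1,\dots,y_k\in\m$ that give a basis of $\m/\m^2$, such that $y_i$ is a generalized eigenvector of eigenvalue $\lambda_i$ in $R/\m^{T+p}$. If $\lambda_i\neq0$, the class of $y_i$ lies in the image of $\delta$, and we choose $y_i\in N$.

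For $j\leq p$ we have $\partial^j(\m^{T+p})\subset\m^T\gr V$. Hence, by Proposition \ref{li}, $Q_p$ is spanned by finitely many monomials
$$(\partial^{j_1}y_{i_1})\cdots(\partial^{j_t}y_{i_t}),\qquad j_1+\dots+j_t=p,$$
and such a monomial is a generalized eigenvector of eigenvalue $\lambda_{i_1}+\dots+\lambda_{i_t}$ in $Q_p$.

Let $s=\lfloor\sqrt n\rfloor+1$. By Lemma \ref{levi}, a nonzero monomial has at most $(\nu-1)s$ factors $\partial^jy_i$ with $y_i\in N$ and $j<s$. It has at most $p/s\leq\sqrt n$ factors with $j\geq s$. So at most $\nu(\sqrt n+1)$ of its factors have $\lambda_i\neq0$, and we can take $C=\nu\max_i|\lambda_i|$.
\end{proof}

\begin{thm}\label{integral}
For every $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\n_x$, we have $\kappa_x(e,f)\in\N$.
\end{thm}

\begin{proof}
Let $k=\kappa_x(e,f)$, and lift $e,h,f$ to $I$. By Lemma \ref{affine}, the elements $f_1$, $k-h_0$, $e_{-1}$ satisfy the $\mathfrak{sl}_2$ relations on $\gr M$, and $\chi e_{-1}=\chi h_0=0$. Hence, in $\gr M$,
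$$\chi f_1^ne_{-1}^n=n!\,k(k-1)\cdots(k-n+1)\,\chi,\qquad\chi f_1^nh_0=2n\,\chi f_1^n.$$
Suppose that $k\notin\N$. Then $\chi f_1^n$ is nonzero in $M_n/M_{n-1/2}$, so $2n$ is an eigenvalue of $h_0$ on $M_n$ for every $n$. This contradicts Lemma \ref{bound}.
\end{proof}

\section{The second Chern class of an associated variety}

We now combine the results of Sections 3 and 4.

\begin{thm}\label{main}
Let $V$ be a vertex superalgebra such that $R_V$ is finitely generated, and let $U$ be the symplectic locus of $X_V$. For every continuous map $\varphi:S^4\rightarrow U$, the integer $\int_{S^4}c_2(\varphi^*TU)$ is even.
\end{thm}

\begin{proof}
We may assume that $\varphi$ is smooth. Let $\theta$ and $F$ be as in Section 3, with $\Sigma=S^4$. Since $\rho(F)$ vanishes along $\varphi$, we have 2-forms $F^\n$ and $F^\sharp$ with values in $\varphi^*\n$ and ${\rm End}(\varphi^*T^*U)$, respectively. By Proposition \ref{local} and Theorem \ref{exact},
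\begin{equation}\label{balance}
\frac1{8\pi^2}\int_{S^4}\tr(F^\sharp\wedge F^\sharp)=2\cdot\frac1{8\pi^2}\int_{S^4}\kappa(F^\n\wedge F^\n).
\end{equation}

First, we identify the left side. For a local holomorphic 1-form $s$ on $U$, set
$$\nabla\varphi^*s=\sum_\alpha\theta^\alpha\,\varphi^*(L_{\rho(a^\alpha)}s),$$
where $L$ is the Lie derivative. By (\ref{theta}), this defines a connection on $\varphi^*T^*U$. Its curvature is $F^\sharp$, because $\rho$ is a homomorphism. Since $H^2(S^4)=0$, the left side of (\ref{balance}) is
$$\int_{S^4}c_2(\varphi^*T^*U)=\int_{S^4}c_2(\varphi^*TU).$$

Next, we show that the right side is even. Consider the pull-back of the Lie algebroid $\A$ to $S^4$ (see \cite{ma}). Its sections are the pairs $(v,\sigma)$, where $v$ is a real vector field and $\sigma$ is a smooth section of $\varphi^*\A$ with anchor $d\varphi(v)$. If $\sigma=\sum f_i\varphi^*\sigma_i$ and $\tau=\sum g_j\varphi^*\tau_j$ with $\sigma_i,\tau_j$ holomorphic, then $[(v,\sigma),(w,\tau)]$ is
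$$\Big([v,w],\ \sum f_ig_j\,\varphi^*[\sigma_i,\tau_j]+\sum v(g_j)\varphi^*\tau_j-\sum w(f_i)\varphi^*\sigma_i\Big).$$
This is a transitive Lie algebroid with isotropy bundle $\varphi^*\n$. The map $v\mapsto(v,\sum\theta^\alpha(v)\,\varphi^*d\bar a^\alpha)$ splits its anchor. By the displayed formula, the curvature of this splitting is $F^\n$.

By Proposition \ref{integ}, $F^\n$ is therefore the curvature of a connection on a principal $H$-bundle. Here $H$ is the simply connected group with Lie algebra $\n_x$, for some $x\in\varphi(S^4)$. Since $\kappa$ is $\A$-invariant, it is the form on the adjoint bundle defined by $\kappa_x$. Thus the right side of (\ref{balance}) is $2\kappa_x(\gamma)$, where $\gamma\in\pi_3(H)$ is the class of the bundle. By Proposition \ref{cw} and Theorem \ref{integral}, $\kappa_x(\gamma)$ is an integer.
\end{proof}

\section{Nilpotent orbits}

In this section we apply Theorem \ref{main} to nilpotent orbits with their standard symplectic structure. We refer to \cite{cm} for the facts on orbits that we use.

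For a closed subgroup $K$ of a connected complex group $G$, let
$$\Lambda(G,K)=\ker(\pi_3(K)\rightarrow\pi_3(G)).$$
By the homotopy exact sequence, $\Lambda(G,K)$ consists exactly of the classes of the $K$-bundles pulled back from $G\rightarrow G/K$ by maps $S^4\rightarrow G/K$.

Let $G$ be semisimple, and let $\OO$ be the orbit of a nilpotent element $e\in\g$. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$, with centralizer $K\subset G$. Let $\g_j$ be the eigenspace of ${\rm ad}\,h$ with eigenvalue $j$.

\begin{prop}\label{orbit}
If $\OO$ is isomorphic to an open Poisson subvariety of an associated variety, then $\tr_{\g_1}(\gamma)$ is even for all $\gamma\in\Lambda(G,K)$.
\end{prop}

\begin{proof}
The pull-back of $T\OO$ to $G/K$ is associated with the $K$-module $\g/\g^e$. We have $\g^e\cong\g_0\oplus\g_1$ and $\g_{-j}\cong\g_j$ as $K$-modules. Hence
\begin{equation}\label{tangent}
\tr_{\g/\g^e}=\tr_{\g_1}+2\sum_{j\geq2}\tr_{\g_j}.
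\end{equation}
The statement follows from Proposition \ref{cw} and Theorem \ref{main}.
\end{proof}

Let $G=SO_n$, and let $m_p$ be the multiplicity of $p$ in the partition of $\OO$. The orbit $\OO$ is special exactly when, for each even part $p$, the number of odd parts smaller than $p$ is even. The next result may be compared with M{\oe}glin's theorem that wave front sets of $p$-adic classical groups are special \cite{mo}.

\begin{coro}\label{special}
Let $\OO\subset\so_n$ be a non-special orbit with $m_q\geq4$ for some odd $q$. Then neither $\overline{\OO}$ nor its normalization is an associated variety.
\end{coro}

\begin{proof}
The identity component of $K$ is the product of the groups $Sp(m_i)$ for $i$ even and $SO(m_i)$ for $i$ odd. As modules for it,
$$\C^n=\bigoplus_i(\C^{m_i})^{\oplus i},\qquad
\g_1=\bigoplus_{i\text{ even},\ j\text{ odd}}(\C^{m_i}\otimes\C^{m_j})^{\oplus\min(i,j)}.$$
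Let $p$ be an even part such that the number of odd parts smaller than $p$ is odd. Let $\gamma_p$ be the class of $Sp(2)\subset Sp(m_p)$. Let $\gamma_q$ be the class of one $SL_2$ factor of $SO(4)\subset SO(m_q)$. The trace forms of $\C^{m_p}$ and $\C^{m_q}$ take the values $1$ on $\gamma_p$ and $2$ on $\gamma_q$, respectively. So $\tr_{\C^n}(\gamma_p)=p$ and $\tr_{\C^n}(\gamma_q)=2q$. Since $n\geq8$, the form $\tr_{\C^n}$ is injective on $\pi_3(G)$. Hence
$$\gamma=q\gamma_p-\tfrac p2\gamma_q\in\Lambda(G,K).$$
The number $\tr_{\g_1}(\gamma_q)$ is even, while
$$\tr_{\g_1}(\gamma_p)=\sum_{j\text{ odd}}\min(p,j)\,m_j\equiv\sum_{j\text{ odd},\ j<p}m_j\equiv1\pmod2.$$
Thus $\tr_{\g_1}(\gamma)$ is odd, and Proposition \ref{orbit} applies.
\end{proof}

\begin{thm}\label{minimal}
Let $\g$ be a simple Lie algebra. The closure of its minimal nilpotent orbit is an associated variety if and only if $\g$ is not of type $B_r$ with $r\geq4$. In particular, there are isolated conical symplectic singularities that are not associated varieties.
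\end{thm}

\begin{proof}
In type $B_r$, the minimal orbit has partition $(2,2,1^{2r-3})$. For $r\geq4$, it satisfies the hypotheses of Corollary \ref{special}.

In the other types, chiral quantizations are known. For $\mathfrak{sl}_n$, $n\geq3$, one can take $L_1(\mathfrak{psl}_{n|n})$ \cite{fs}. In type $D$ one can take $L_{-2}(\g)$, and in type $E$ one can take $L_{-h^\vee/6-1}(\g)$ \cite{am}. For $C_r$ (including $A_1$ and $B_2$), $B_3$ and $F_4$, one takes $L_k(\g)$ at an admissible level with denominator 2, and for $G_2$ with denominator 3 \cite{a2}.
\end{proof}

\begin{rem}\ \
\begin{enumerate}
\item For the minimal orbit of $\so_n$, $n\geq8$, the form (\ref{tangent}) takes the value $n-8$ on $\gamma_2-\gamma_1$. Since $n=10$ is realized, the modulus 2 in Theorem \ref{main} is best possible.
\item If the conjecture of \cite{ber} holds, then the varieties in Corollary \ref{special} are not Higgs branches of four-dimensional $\mathcal{N}=2$ superconformal field theories.
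\end{enumerate}
\end{rem}

\section{Vertex algebras associated with induced symplectic varieties}

We end with a class of smooth varieties for which the converse of Theorem \ref{main} holds.

Let $K\subset G$ be connected semisimple algebraic groups, and let $W$ be a finite-dimensional symplectic $K$-module. Let $X(G,K,W)$ be the Hamiltonian reduction of $T^*G\times W$ by $K$. It is a smooth affine symplectic variety, isomorphic to the vector bundle $G\times_K(\kk^\perp\oplus W)$ over $G/K$. We write $J_\infty Y$ for the arc space of a scheme $Y$. The construction below is the BRST reduction used in \cite{a3}, with one extra $C_2$-cofinite factor.

\begin{thm}\label{induced}
The variety $X=X(G,K,W)$ is an associated variety if and only if $\tr_W(\gamma)$ is even for all $\gamma\in\Lambda(G,K)$. In that case it is the associated variety of a purely even vertex algebra.
\end{thm}

\begin{proof}
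The restriction of $TX$ to $G/K$ is associated with $\g/\kk\oplus(\g/\kk)^*\oplus W$. So the condition is necessary, by Theorem \ref{main}. Assume now that it holds.

First, we choose levels. We identify invariant forms with functionals on $\pi_3$, and we write $\tr_\kk$ and $\tr_\g$ for the Killing forms. Since $\pi_3(G)$ is torsion-free, $\Lambda(G,K)$ is a direct summand of $\pi_3(K)$. Hence there is an integer-valued form $\ell$ on $\pi_3(K)$ that agrees with $\frac12\tr_W-\tr_\kk$ on $\Lambda(G,K)$. The difference is then the restriction of an invariant form $k$ on $\g$, so that
\begin{equation}\label{level}
k|_\kk-\tfrac12\tr_W+\ell=-\tr_\kk.
\end{equation}
We add a large integer multiple of $\tr_\g|_\kk$ to $\ell$, and subtract the same multiple of $\tr_\g$ from $k$. Then $\ell$ is a positive integral level on each simple factor of $\kk$.

Next, we construct $V$. Let $\mathcal D$ be the algebra of chiral differential operators on $G$ in which the currents of the right action have level $k$. It satisfies $\gr\,\mathcal D=\C[J_\infty T^*G]$ (see \cite{ag,gms2,a3}). Let $\mathcal S$ be the $\beta\gamma$-system on $W$. It satisfies $\gr\,\mathcal S=\C[J_\infty W]$, and it has $\kk$-currents of level $-\frac12\tr_W$. Let $L$ be the simple affine vertex algebra of $\kk$ at level $\ell$, so that $R_L$ is finite-dimensional and local. By (\ref{level}), the BRST complex
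$$\mathcal C=\mathcal D\otimes\mathcal S\otimes L\otimes(bc\text{-system on }\kk)$$
is a differential vertex superalgebra. We set $V=H^0(\mathcal C)$, which is purely even.

The differential preserves the filtration of Proposition \ref{li}. The complex $\gr\,\mathcal C$ is the classical BRST complex for the action of $J_\infty K$. The components of the moment map are fibre coordinates of $T^*G$, plus terms from the other factors. So they and their derivatives are polynomial generators, and the Koszul homology is concentrated in degree zero. There it equals
$$E=\C[J_\infty G]\otimes E',\qquad E'=\C[J_\infty(\kk^\perp\times W)]\otimes\gr L.$$

Write $J_\infty K=K\ltimes K_1$, with $K_1$ pro-unipotent. The $K_1$-bundle $J_\infty G\rightarrow J_\infty G/K_1$ is trivial. Hence $\C[J_\infty G]\otimes E''$ is a cofree $K_1$-module for every rational $J_\infty K$-module $E''$. Since $K$ is semisimple, the $J_\infty K$-invariants of this tensor product depend exactly on $E''$. Moreover, the Hochschild--Serre spectral sequence and Whitehead's lemma give
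$$H^0(\gr\,\mathcal C)=E^{J_\infty K},\qquad H^{1}(\gr\,\mathcal C)=H^{-1}(\gr\,\mathcal C)=0.$$
The complex $\mathcal C$ is $\frac12\N$-graded by conformal weight, and its filtration is finite in each weight. Therefore the induced filtration $\Phi^p$ of $V$ has associated graded algebra $E^{J_\infty K}$.

Finally, we compute $R_V$. Let $Y=\kk^\perp\times W\times\Spec R_L$. Then $E'$ is an equivariant quotient of $\C[J_\infty Y]$. By the exactness just noted, $E^{J_\infty K}$ is a quotient of
$$\C[J_\infty(G\times Y)]^{J_\infty K}=\C[J_\infty(G\times_KY)].$$
So it is generated, as a differential algebra, by its degree-zero part $\C[G\times_KY]$. This gives $\Phi^p=F^pV+\Phi^{p+1}$ for all $p$. By finiteness in each weight, $\Phi^p=F^pV$. Hence $R_V=\C[G\times_KY]$, with the Poisson bracket of the Hamiltonian reduction of $T^*G\times W\times\Spec R_L$. This algebra is finitely generated, and its reduced spectrum is $X$.
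\end{proof}

\begin{coro}
Let $G=Sp(4)$ and $K=Sp(2)\times Sp(2)$. Let $W$ be the sum of $m$ copies of the defining module of the first factor. The smooth affine symplectic variety $X(G,K,W)$, of dimension $8+2m$, is an associated variety if and only if $m$ is even.
\end{coro}

\begin{proof}
The group $\Lambda(G,K)$ is generated by the difference of the classes of the two factors. On this generator, $\tr_W$ takes the value $m$.
\end{proof}

\section{Appendix}

We write the vertex operators of a vertex superalgebra as $Y(a,z)=\sum_{n\in\Z}a_nz^{-n-1}$. We have $\1_n=\delta_{n,-1}$, $(\partial a)_n=-na_{n-1}$, and $a_nb=0$ for large $n$. For $a,b$ even or odd, let $\epsilon=-1$ if both are odd, and $\epsilon=1$ otherwise. The following identities hold for all $m,n\in\Z$ (see \cite{k}):
\begin{eqnarray}
a_mb_n-\epsilon\,b_na_m&=&\sum_{j\geq0}\binom mj(a_jb)_{m+n-j},\label{comm}\\
a_nb&=&\epsilon\sum_{j\geq0}\frac{(-1)^{n+j+1}}{j!}\,\partial^j(b_{n+j}a),\label{skew}\\
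(a_mb)_n&=&\sum_{j\geq0}(-1)^j\binom mj\left(a_{m-j}b_{n+j}-(-1)^m\epsilon\,b_{m+n-j}a_j\right).\label{iter}
\end{eqnarray}

\begin{thebibliography}{BDFRT}

\bibitem[A1]{a1} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, {\em Math. Z.} 270 (2012), 559--575.

\bibitem[A2]{a2} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, {\em Int. Math. Res. Not.} (2015), 11605--11666.

\bibitem[A3]{a3} T. Arakawa, Chiral algebras of class $\mathcal S$ and Moore--Tachikawa varieties, arXiv:1811.01577.

\bibitem[ADS]{ads} T. Arakawa, X. Dai and B. Song, Faithful localization of vertex algebra modules, arXiv:2610.34953.

\bibitem[AFM]{afm} T. Arakawa, A. E. V. Ferrari and S. M\"oller, Vertex superalgebras for hypertoric varieties and 3d abelian gauge theories, arXiv:2606.24708.

\bibitem[AKM]{akm} T. Arakawa, T. Kuwabara and S. M\"oller, Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $\mathcal N=4$ symmetry, arXiv:2309.17308.

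\bibitem[AM]{am} T. Arakawa and A. Moreau, Joseph ideals and lisse minimal $W$-algebras, {\em J. Inst. Math. Jussieu} 17 (2018), 397--417.

\bibitem[AG]{ag} S. Arkhipov and D. Gaitsgory, Differential operators on the loop group via chiral algebras, {\em Int. Math. Res. Not.} (2002), 165--210.

\bibitem[BeR]{ber} C. Beem and L. Rastelli, Vertex operator algebras, Higgs branches, and modular differential equations, {\em JHEP} 08 (2018), 114.

\bibitem[BSV]{bsv} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, Relative Langlands duality, arXiv:2409.04677.

\bibitem[BDFRT]{bdfrt} A. Braverman, G. Dhillon, M. Finkelberg, S. Raskin and R. Travkin, Coulomb branches of noncotangent type, arXiv:2201.09475.

\bibitem[Br]{br} P. Bressler, The first Pontryagin class, {\em Compos. Math.} 143 (2007), 1127--1163.

\bibitem[BN]{bn} D. Butson and S. Nair, On the deformation theory of chiral quantizations, arXiv:2606.27341.

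\bibitem[CM]{cm} D. Collingwood and W. McGovern, {\em Nilpotent Orbits in Semisimple Lie Algebras}, Van Nostrand Reinhold, 1993.

\bibitem[CSYZ]{csyz} I. Coman, M. Shim, M. Yamazaki and Y. Zhou, Chiralization of quiver varieties, arXiv:2606.23807.

\bibitem[CF]{cf} M. Crainic and R. L. Fernandes, Integrability of Lie brackets, {\em Ann. of Math.} 157 (2003), 575--620.

\bibitem[DM]{dm} C. Dong and G. Mason, Integrability of $C_2$-cofinite vertex operator algebras, {\em Int. Math. Res. Not.} (2006), Art. ID 80468.

\bibitem[EZ]{ez} J. Ekstrand and M. Zabzine, Courant-like brackets and loop spaces, {\em JHEP} 03 (2011), 074.

\bibitem[FS]{fs} A. E. V. Ferrari and A. Suter, $L_1(\mathfrak{psl}_{n|n})$ from BRST reductions, associated varieties and nilpotent orbits, arXiv:2409.13028.

\bibitem[GN]{gn} M. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite $W$-algebras, {\em Comm. Math. Phys.} 238 (2003), 305--331.

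\bibitem[GMS1]{gms} V. Gorbounov, F. Malikov and V. Schechtman, Gerbes of chiral differential operators II. Vertex algebroids, {\em Invent. Math.} 155 (2004), 605--680.

\bibitem[GMS2]{gms2} V. Gorbounov, F. Malikov and V. Schechtman, On chiral differential operators over homogeneous spaces, {\em Int. J. Math. Math. Sci.} 26 (2001), 83--106.

\bibitem[K]{k} V. Kac, {\em Vertex Algebras for Beginners}, second edition, Amer. Math. Soc., 1998.

\bibitem[Le]{le} H. Levi, On the structure of differential polynomials and on their theory of ideals, {\em Trans. Amer. Math. Soc.} 51 (1942), 532--568.

\bibitem[Li]{li} H. Li, Abelianizing vertex algebras, {\em Comm. Math. Phys.} 259 (2005), 391--411.

\bibitem[LWX]{lwx} Z.-J. Liu, A. Weinstein and P. Xu, Manin triples for Lie bialgebroids, {\em J. Differential Geom.} 45 (1997), 547--574.

\bibitem[Ma]{ma} K. Mackenzie, {\em General Theory of Lie Groupoids and Lie Algebroids}, Cambridge Univ. Press, 2005.

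\bibitem[MSV]{msv} F. Malikov, V. Schechtman and A. Vaintrob, Chiral de Rham complex, {\em Comm. Math. Phys.} 204 (1999), 439--473.

\bibitem[Mo]{mo} C. M{\oe}glin, Front d'onde des repr\'esentations des groupes classiques $p$-adiques, {\em Amer. J. Math.} 118 (1996), 1313--1346.

\bibitem[Se]{se} P. \v{S}evera, Letters to Alan Weinstein about Courant algebroids, arXiv:1707.00265.

\bibitem[STZ]{stz} H. Shimizu, Y. Tachikawa and G. Zafrir, Anomaly matching on the Higgs branch, {\em JHEP} 12 (2017), 127.

\bibitem[W]{w} E. Witten, An $SU(2)$ anomaly, {\em Phys. Lett. B} 117 (1982), 324--328.

\bibitem[Y]{y} G. Yamskulna, Vertex Poisson algebras associated with Courant algebroids and their deformations; I, arXiv preprint, September 2005.

\bibitem[Z]{z} Y. Zhu, Modular invariance of characters of vertex operator algebras, {\em J. Amer. Math. Soc.} 9 (1996), 237--302.

\end{thebibliography}

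\end{document}
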